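\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pty}{par}
\def\la{\lambda}
\def\ka{\kappa}
\def\ep{\varepsilon}
\def\om{\omega}
\def\bu{{\bullet}}
\def\ci{{\circ}}
\def\cO{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}

\begin{document}

\title[Motivic Segre classes of cominuscule Grassmannians]
{Littlewood--Richardson rules for the motivic Segre classes of cominuscule Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove positive puzzle rules for all products of motivic Segre classes of Schubert cells in the equivariant $K$-theory of Lagrangian and maximal orthogonal Grassmannians. These classes depend on a parameter $q$ and become the structure sheaves of Schubert varieties at $q=0$. The rules therefore extend the Pieri rules of Buch and Ravikumar to arbitrary factors, to the equivariant setting, and to all $q$. Together with the type A rule of Knutson and Zinn-Justin, they cover every cominuscule Grassmannian. The proof uses solutions of the reflection equation with values in noncommutative algebras.
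\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Lagrangian Grassmannian $\LG(n,2n)$ or a maximal orthogonal Grassmannian $\OG(n,2n)\cong\OG(n-1,2n-1)$. These are the cominuscule Grassmannians outside type A. This paper gives a positive multiplication rule for a one-parameter deformation of the Schubert basis of the equivariant Grothendieck ring $K_T(X)$.

The Schubert structure sheaves $\cO^\la$ are indexed by strict partitions $\la$, with $|\la|$ equal to the codimension. By a theorem of Brion \cite{Br}, the coefficient of $\cO^\nu$ in $\cO^\la\cdot\cO^\mu\in K(X)$ has sign $(-1)^{|\nu|-|\la|-|\mu|}$. Buch and Ravikumar \cite{BR} expressed its absolute value as a number of tableaux when $\mu$ has a single part. For $\OG(n,2n)$ this led to a full Littlewood--Richardson rule \cite{CTY,BS}, while for $\LG(n,2n)$ Pechenik and Yong conjectured upper and lower bounds \cite{PY2}. Pieri rules have also been found in equivariant cohomology \cite{LR} and in quantum $K$-theory \cite{BCP}. In equivariant $K$-theory, positivity was proved geometrically by Anderson, Griffeth, and Miller \cite{AGM}, and a tableau rule is known in type A \cite{PY1}.

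The motivic Chern classes of the Schubert cells \cite{BSY,AMSS1} form a basis that depends on a parameter $y=-q$. The dual basis consists of the {\em motivic Segre classes\/} $S^\la$, which are a form of the $K$-theoretic stable envelopes of $T^*X$ and satisfy $S^\la|_{q=0}=\cO^\la$. We study the constants defined by
\begin{equation}\label{eq:c}
S^\la\cdot S^\mu=\sum_\nu c^\nu_{\la\mu}\,S^\nu .
\end{equation}
For Grassmannians of type A, Knutson and Zinn-Justin \cite{KZ} gave a positive puzzle rule for such products, and Fan, Guo, Su, and Xiong \cite{FGSX} proved a Pieri formula. For arbitrary $G/P$ there is a formula for multiplying these classes by line bundles \cite{MNS2}, and a formula with cancellations for the cohomological limit of \eqref{eq:c} \cite{Su}. We know of no positive rule for \eqref{eq:c} on Lagrangian or orthogonal Grassmannians, even when $\mu$ has one part.

Our main results, Theorems~\ref{thm:OG} and~\ref{thm:LG}, are such rules for all $\la,\mu,\nu$. They have the form
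\[
c^\nu_{\la\mu}=(-1)^{|\nu|-|\la|-|\mu|}\sum_\pi q^{e(\pi)}
\prod_{\alpha}\frac{e^{-\alpha}-1}{1-qe^{-\alpha}}
\prod_{\alpha'}\frac{(1-q)e^{-\alpha'/2}}{1-qe^{-\alpha'}} .
\]
The sum is over {\em puzzles}, which are certain colorings of the edges in a parallelogram of $n(n+1)$ boxes with four colors. Each puzzle determines an integer $e(\pi)\ge0$, a set of positive roots $\alpha$, and, in the Lagrangian case only, a set of long positive roots $\alpha'$. All factors are positive when $0<q<1$ and $1<e^{-\alpha}<1/q$ for all positive roots, so nothing cancels. In the non-equivariant limit, $\pm c^\nu_{\la\mu}$ is a polynomial in $q$, and each of its coefficients counts puzzles. The Pieri coefficients of \cite{BR} are the constant terms of these polynomials for one-part $\mu$. We do not give a bijection with the tableaux of \cite{BR}, and we do not treat non-maximal isotropic Grassmannians.

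As in \cite{KZ}, we test the product formula at torus fixed points and move between them with $R$-matrices; the upper half of our parallelogram is a puzzle of the kind used there. The last simple reflection calls for the reflection equation \cite{Sk}, which was applied to a restriction problem in Schubert calculus in \cite{HKZ}. Our solutions take values in an algebra, on which we construct a linear functional from Temperley--Lieb link patterns. This functional is responsible for the one non-local condition on puzzles. The orthogonal solution is of the constant type studied by Noumi \cite{No}. The Lagrangian one is modeled on the Hecke modules of Lusztig and Vogan \cite{LV}, and it uses a sign-twisted form of Hayashi's $q$-Clifford algebra \cite{Ha}.

Section~\ref{sec:mc} reduces \eqref{eq:c} to an identity between explicit vectors. Section~\ref{sec:board} contains the combinatorics shared by the two cases. Section~\ref{sec:OG} treats orthogonal Grassmannians and Section~\ref{sec:LG} treats Lagrangian Grassmannians.

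\section{Motivic Chern classes}\label{sec:mc}

Give $\mathbb C^{2n}$ the ordered basis $e_1,\dots,e_n,e_n^*,\dots,e_1^*$ and a symplectic or orthogonal form that pairs $e_i$ with $e_i^*$. Let $X$ be the variety of maximal isotropic subspaces; in the orthogonal case we keep both components for now. Let $T$ and $B$ be the groups of diagonal and upper triangular isometries, and let $z_i\in K_T(\mathrm{pt})$ be the class of $\mathbb Ce_i^*$. The characters $e^{-\alpha}$ for positive roots $\alpha$ are $z_i/z_j$ and $z_iz_j$ for $i<j$, and also $z_i^2$ in the symplectic case. We write $q=v^2=\ka^4$ and use rational functions in $\ka$ and the other variables as scalars.

A word $\la\in\{\bu,\ci\}^n$ determines the fixed point spanned by the $e_i$ with $\la_i=\ci$ and the $e_i^*$ with $\la_i=\bu$. Its strict partition has one part for each $i$ with $\la_i=\bu$, equal to $n+1-i$ in the symplectic case and $n-i$ in the orthogonal case. The sum $|\la|$ of the parts is the dimension of the $B$-orbit of this point. Let $m(\la)$ be the number of letters $\ci$. We take $\OG(n,2n)$ to be the component where $m(\la)$ is even.

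Let $\MC_\la\in K_T(X)[q]$ be the motivic Chern class of the $B$-orbit, with $y=-q$, and define $S^\la$ by $\chi_X(S^\la\cdot\MC_\mu)=\delta_{\la,\mu}$. The classes $\MC_\la$ form a basis, which is triangular with respect to the classes of fixed points and remains a basis at $z_1=\dots=z_n=1$. At $q=0$ it is the basis of boundary ideal sheaves of Schubert varieties. Hence $S^\la|_{q=0}=\cO^\la$ is the class of the opposite Schubert variety. See \cite{AMSS1,AMSS2} for these facts.

We write tensors as linear combinations of words, and $f_w$ denotes the coefficient of the word $w$ in $f$. For any ordered alphabet, define symmetric matrices on words of length two by
\[
E(cc)=0,\qquad E(cd)=dc+v^{\sgn(c-d)}\,cd\quad(c\ne d),
\]
\[
R(x)=1+v\eta(x)E,\qquad\text{where }\ \eta(x)=\frac{x-1}{1-qx}.
\]
A subscript $i$ means that the matrix acts in positions $i,i+1$. We have the Hecke relations $E^2=(v+v^{-1})E$ and $E_1E_2E_1-E_1=E_2E_1E_2-E_2$. The matrix $R$ is the standard trigonometric $R$-matrix, so it satisfies the Yang--Baxter equation and $R(x)R(1/x)=R(1)=1$ \cite[\S2]{KZ}.

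Suppose a list $y=(y_1,\dots,y_k)$ of parameters is attached to the positions of a tensor. To {\em transport\/} the tensor along a permutation, factor the permutation into adjacent transpositions, and apply $R_i(y_{i+1}/y_i)$ whenever the current entries $y_i,y_{i+1}$ are exchanged. By the identities above, the result does not depend on the factorization. A tensor-valued function $f(y)$ is {\em covariant\/} if $f(s_iy)=R_i(y_{i+1}/y_i)f(y)$ for all $i<k$. We write $1/y$ for the list of inverses.

Let $U$ be spanned by the alphabet $\bu<\ci$. In the orthogonal case let $\rho(x)$ be the operator on $U$ that exchanges the two letters. In the symplectic case set
\[
\rho(x)\ci=(1+q\eta(x^2))\,\ci+v\eta(x^2)\,\bu,\qquad
\rho(x)\bu=(1+\eta(x^2))\,\bu+v\eta(x^2)\,\ci .
\]
In both cases $\rho(x)$ is symmetric and $\rho(x)\rho(1/x)=1$.

The group of signed permutations acts on $K_T(X)$ from the left. Its generator $s_n$ inverts $z_n$ and changes the last letter of a fixed point. Let $s$ be the reflection in a simple root $\alpha$. Mihalcea, Naruse, and Su \cite[Thm.~1.2]{MNS1} proved that the operator $\big((1-qe^{-\alpha})s-(1-q)\big)/(1-e^{-\alpha})$ sends $\MC_\la$ to $\MC_{s\la}$ if $|s\la|>|\la|$, to $q\MC_\la$ if $s\la=\la$, and to $(q-1)\MC_\la+q\MC_{s\la}$ otherwise. If we identify the word $\la\in U^{\otimes n}$ with $(-v)^{-|\la|}\MC_\la$, this says that
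\begin{equation}\label{eq:act}
(s_i\cdot f)(z)=R_i(z_i/z_{i+1})f(s_iz)\quad(i<n),\qquad
(s_n\cdot f)(z)=\rho(z_n)f(s_nz),
\end{equation}
with $\rho$ acting on the last letter. In the orthogonal case the second formula holds because $s_n$ normalizes $B$ and so permutes the cells. The class of the fixed point $I$ is
\[
p_I=\sum_\la(-v)^{|\la|}\,S^\la|_I\;\la ,
\]
and it equals $g\cdot\ci^n$ for any $g$ that maps the fixed point $\ci^n$ to $I$. Inverting the arguments of $R$ and $\rho$ in \eqref{eq:act} gives a second action, written $*$. Set $p_I^*=g*\bu^n$ for any $g$ that maps the fixed point $\bu^n$ to $I$.

From now on, all words in $\{\bu,\ci\}$ are assumed to have $m$ even in the orthogonal case.

\begin{lemma}\label{lem:crit}
If scalars $C^\nu_{\la\mu}$ satisfy $\sum_\la p^*_{I,\la}C^\nu_{\la\mu}=p^*_{I,\nu}\,p_{I,\mu}$ for all $I,\mu,\nu$, then $c^\nu_{\la\mu}=(-v)^{|\nu|-|\la|-|\mu|}C^\nu_{\la\mu}$.
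\end{lemma}
\begin{proof}
Make the words orthonormal. Since $R$ and $\rho$ are symmetric and are inverted by inverting their arguments, we have $(g*f,g\cdot f')=g(f,f')$. By triangularity, $\bu^n$ occurs in $p_J$ exactly when $J=\bu^n$. Hence $(p_I^*,p_J)\ne0$ exactly when $I=J$, and the $p_I^*$ form a basis. Multiply the hypothesis by $p_{J,\nu}$ and sum over $\nu$. The right side becomes $(p_I^*,p_J)p_{I,\mu}=(p_I^*,p_J)p_{J,\mu}$. As this holds for every $I$, we obtain $\sum_\nu C^\nu_{\la\mu}p_{J,\nu}=p_{J,\la}p_{J,\mu}$. This is \eqref{eq:c} restricted to $J$.
\end{proof}

For a letter $o\in\{\bu,\ci\}$, define $G^o(y_1,\dots,y_k)\in U^{\otimes k}$ as follows. Start with $o^k$. For $i=1,\dots,k$ in turn, apply $\rho(y_i)$ to the last letter, followed by $R_{k-1}(y_iy_{i+1})$, $R_{k-2}(y_iy_{i+2}),\dots,R_i(y_iy_k)$. By \eqref{eq:act} we have $p_{\bu^n}=G^\ci(z)$ and $p^*_{\ci^n}=G^\bu(1/z)$, so $G^o$ is covariant. More generally, let $m(I)=k$, and let $z_\ci$ and $z_\bu$ be the sublists of $z$ at the positions of $\ci$ and $\bu$ in $I$. Then \eqref{eq:act} gives
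\begin{equation}\label{eq:points}
\begin{aligned}
p_I&=\text{the transport of $\ci^k\,G^\ci(z_\bu)$ from $(z_\ci,z_\bu)$ to $z$},\\
p_I^*&=\text{the transport of $\bu^{n-k}\,G^\bu(1/z_\ci)$ from $(1/z_\bu,1/z_\ci)$ to $1/z$}.
\end{aligned}
\end{equation}

We will recognize $G^\bu$ by an interpolation argument in the style of Izergin and Korepin. Below, $y'$ denotes the remaining variables of a list after the first one or two are removed.

\begin{lemma}\label{lem:char}
Let $f_k(y_1,\dots,y_k)\in U^{\otimes k}$ be covariant, with $f_0=1$ and with $k$ even in the orthogonal case. Let $g_k$ be the coefficient of $\bu^k$ in $f_k$. Set $\Delta=\prod_{j=1}^k(1-qy_1y_j)$, omitting $j=1$ in the orthogonal case. Assume the following.
\begin{enumerate}
\item[(a)] In the symplectic and orthogonal cases respectively,
\begin{align*}
f_k(y)_{\ci w}&=f_{k-1}(y')_w\prod_{j\ge1}v\eta(y_1y_j),\\
f_k(y)_{\ci\ci w}&=f_{k-2}(y')_w\prod_{i\le2,\ j>i}v\eta(y_iy_j).
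\end{align*}
\item[(b)] $\Delta g_k$ is a polynomial in $y_1$ of degree at most $\deg_{y_1}\Delta$ that vanishes at $y_1=0$.
\item[(c)] $g_k(x,1/x,y')=g_{k-2}(y')$, and in the symplectic case $g_k(\pm1,y')=g_{k-1}(y')$.
\end{enumerate}
Then $f_k=G^\bu$.
\end{lemma}
\begin{proof}
We first check these properties for $G^\bu$. The first letter is settled in round $i=1$, which is the only round that involves $y_1$. This letter is $\ci$ only if each step of the round uses an off-diagonal entry, and then $\bu^{k-1}$ is left behind. This gives (a). Otherwise some step contributes a factor $1+\eta(y_1y_j)$, which vanishes at $y_1=0$. This gives (b). Part (c) follows from $\rho(1/x)R(1)\rho(x)=1$ and, in the symplectic case, $\rho(\pm1)=1$.

It remains to see that the properties determine $f_k$ by induction. Covariance makes $g_k$ symmetric. So (b) and (c) prescribe $\Delta g_k$ at $1+\deg_{y_1}\Delta$ values of $y_1$, which determines it. Part (a) determines the coefficients of the words $\ci^r\bu^{k-r}$ with $r>0$. All other coefficients follow from covariance, because
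\[
f_k(s_iy)_{\dots\ci\bu\dots}=(1+q\eta)f_k(y)_{\dots\ci\bu\dots}+v\eta\,f_k(y)_{\dots\bu\ci\dots},
\qquad\eta=\eta(y_{i+1}/y_i).\qedhere
\]
\end{proof}

\section{Colorings of the board}\label{sec:board}

Let $V$ be spanned by the {\em colors\/} $0<1<2<3$, and let $\cB$ be an associative algebra. Elements of the spaces $V^{\otimes k}\otimes\cB$ are multiplied by concatenating words and multiplying coefficients. A {\em wall\/} is a function $K(x)\in V^{\otimes2}\otimes\cB$ that satisfies the reflection equation
\begin{equation}\label{eq:RE}
R_1(y/x)R_2(xy)K(x)K(y)=R_3(y/x)R_2(xy)K(y)K(x).
\end{equation}
Equivalently, transport from $(x,1/x,y,1/y)$ to $(y,1/y,x,1/x)$ takes $K(x)K(y)$ to $K(y)K(x)$.

Given a wall, let $Z(y)$ be the transport of $K(y_1)\cdots K(y_k)$ from the list $(y_1,1/y_1,\dots,y_k,1/y_k)$ to $(y,1/y)$. We picture it as a staircase of boxes $(i,j)$ with $1\le i\le j\le k$, in matrix coordinates. The box $(i,i)$ has only a top and a right edge, on which it creates $K(y_i)$. A box $(i,j)$ with $i<j$ applies $R(y_iy_j)$ to its {\em inputs\/} (left, bottom) and produces its {\em outputs\/} (top, right). The result is read along the top of the staircase and then down its right side. Each such box preserves the multiset of colors.

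\begin{lemma}\label{lem:Z}
The tensor $\sum_{w\in\{0,2\}^k}Z(y)_{w3^k}\,w$ is covariant. Furthermore:
\begin{enumerate}
\item[(a)] For $w\in\{0,2\}^{k-1}$, and up to terms that begin with $K(y_1)_{20}$ or $K(y_1)_{22}$,
\[
Z(y)_{2w3^k}=K(y_1)_{23}\,Z(y')_{w3^{k-1}}\prod_{j>1}v\eta(y_1y_j).
\]
\item[(b)] Each term of $Z(y)_{0^k3^k}$ has a factor $K(y_1)_{03}$ or $1+\eta(y_1y_j)$.
\item[(c)] $Z(x,1/x,y')_{0^k3^k}=K(x)_{00}\,Z(y')_{0^{k-2}3^{k-2}}\,K(1/x)_{33}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Transport among the last $k$ positions does not change the coefficient of a word ending in $3^k$. Covariance therefore follows from \eqref{eq:RE}. If the box $(1,1)$ creates $23$, then the $3$ must cross the entire first row, since no top edge has color $3$. This proves (a). In (b), the first row must change from $0$ to $3$ at some box, and this box contributes the stated factor. In (c) the box $(1,2)$ applies $R(1)=1$. So $K(x)$ stays in the first two positions, and both positions of $K(1/x)$ go among the last $k$. Move them to the end and use \eqref{eq:RE}.
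\end{proof}

Set
\[
L(x)=E+v\eta(x)=v\eta(x)\,R\big(1/(qx)\big),
\]
and let $J(x)$ be a scalar multiple of $K(1/(vx))$. Define $\Psi(y)\in V^{\otimes k}\otimes\cB$ by placing $J(y_i)$ and $L(y_iy_j)$ in the staircase, giving all its top edges the color $1$, and reading the right side. Up to a symmetric scalar, this is a transport in which row $i$ has parameter $vy_i$ and column $j$ has parameter $1/(vy_j)$. So $\Psi$ is covariant by \eqref{eq:RE}.

An $L$-box with top color $1$ and left color $c\ne1$ must have bottom color $1$ and right color $c$, and its weight is $1$. We call such a box {\em frozen}. It follows that
\begin{equation}\label{eq:split}
\Psi(y,\tilde y)=\Psi(y)\Psi(\tilde y)\quad\text{if no word in $\Psi(y)$ contains the color $1$.}
\end{equation}
Since $L(1)=E$, a single variable $x$ satisfies $\Psi(x,1/x)_{1d}=0$ and
\begin{equation}\label{eq:two}
\Psi(x,1/x)_{cd}=J(x)_{1c}J(1/x)_{1d}+v^{\sgn(1-c)}J(x)_{11}J(1/x)_{cd}\qquad(c\ne1).
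\end{equation}

Write $\la[cd]$ for the word obtained from $\la$ by replacing $\bu$ with $c$ and $\ci$ with $d$.

\begin{lemma}\label{lem:twocol}
Use the following scalars in place of $J(x)_{cd}$ in the definition of $\Psi$. In the orthogonal case use $\delta_{c,d}$. In the symplectic case use $v\eta(x^2)$ if $c=d$, and $\ka^s+\ka^{-s}v\eta(x^2)$ with $s=\sgn(c-d)$ otherwise. Then
\[
\Psi(y)_{\la[01]}=\ka^{k-m(\la)}G^\bu(y)_\la
\quad\text{and}\quad
\Psi(y)_{\mu[13]}=\ka^{-m(\mu)}G^\ci(y)_\mu .
\]
\end{lemma}
\begin{proof}
Let $(d,o)$ be $(0,\bu)$ or $(3,\ci)$. Only the colors $1$ and $d$ occur. On top and bottom edges read $1$ as $o$, and on left and right edges read $d$ as $o$; the other color is read as the other letter. View each box as a map from (top, left) to (right, bottom).

A box with four equal colors exchanges two different letters and has weight $v\eta$. A box in which two colors cross fixes two equal letters and has weight $1$. A box with top and left color $c$, and right and bottom color $c'\ne c$, fixes two different letters and has weight $v^s(1+v^{1-s}\eta)$, where $s=\sgn(c-c')$. These are the entries of $R$, apart from the factor $v^s$. In the same way the diagonal boxes give the entries of $\rho$, apart from a factor $\ka^s$ when their two colors differ.

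So we obtain $G^o(y)$, with an extra factor $\ka^{\sgn(c-c')}$ each time the color changes from $c$ to $c'$ on a path that goes down column $i$ and then along row $i$. The product of these factors is $\ka^{\sgn(1-d)}$ for a path ending in $d$, and $1$ otherwise.
\end{proof}

The {\em board\/} consists of the boxes $(i,j)$ with $1\le j\le n$ and $j\le i\le n+j$. The boxes $(j,j)$ are {\em roof boxes}. The boxes $(n+j,j)$ are {\em wall boxes\/} and have only a top and a right edge. All other boxes are {\em inner}. The box $\square=(i,j)$ has the parameter $x_\square=z_j/z_i$ if $i\le n$, and $x_\square=z_{i-n}z_j$ otherwise. For $n=3$ the board is
\[
\renewcommand{\arraystretch}{1.5}
\newcommand{\bx}[1]{\framebox[3.2em]{\strut$#1$}}
\begin{array}{rcccl}
\la_1&\bx{1}&\nu_1\\
\la_2&\bx{z_1/z_2}&\bx{1}&\nu_2\\
\la_3&\bx{z_1/z_3}&\bx{z_2/z_3}&\bx{1}&\nu_3\\
&\bx{z_1^2}&\bx{z_1z_2}&\bx{z_1z_3}&\mu_1\\
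&&\bx{z_2^2}&\bx{z_2z_3}&\mu_2\\
&&&\bx{z_3^2}&\mu_3
\end{array}
\]
The {\em boundary\/} $(\la,\mu,\nu)$ prescribes the following colors, read from top to bottom. The left ends of the first $n$ rows spell $\la[01]$, and their right ends spell $\nu[02]$. The right ends of the last $n$ rows spell $\mu[13]$. The top edge of each roof box has color $1$.

Put $E=L(1)$ in the roof boxes, $L(x_\square)$ in the inner boxes, and $J(z_1),\dots,J(z_n)$ in the wall boxes, multiplied in this order. Let $D^\nu_{\la\mu}\in\cB$ be the resulting sum over all colorings with boundary $(\la,\mu,\nu)$. Let $\pty(a)\in\{0,1\}$ be the parity of an integer $a$, and set
\[
\beta(\la,\mu,\nu)=3m(\nu)+m(\mu)-m(\la)+\pty\big(m(\mu)+m(\nu)\big).
\]

\begin{prop}\label{prop:red}
Assume that no word in $\Psi(x,1/x)$ contains the color $1$. Let $\om_0,\om_1,\dots$ be linear functionals on $\cB$. Assume the following for all lists $y$ of length $k$, with $k$ even in the orthogonal case.
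\begin{enumerate}
\item[(A)] For $\xi\in\cB$ we have $\om_k(\Psi(y)_{\la[01]}\,\xi)=\ka^{k-m(\la)}G^\bu(y)_\la\,\om_{m(\la)}(\xi)$. If $w$ contains a $2$ but no $3$, then $\om_k(\Psi(y)_w\,\xi)=0$.
\item[(B)] For any list $\tilde y$, and with $r=m(\nu)$ and $l=m(\mu)$,
\[
\om_k\big(\Psi(y,1/y)_{\nu[02]3^k}\,\Psi(\tilde y)_{\mu[13]}\big)
=\ka^{-3r-l-\pty(k+r+l)}\,G^\bu(y)_\nu\,G^\ci(\tilde y)_\mu .
\]
\end{enumerate}
Then $c^\nu_{\la\mu}=(-v)^{|\nu|-|\la|-|\mu|}\,\ka^{\beta(\la,\mu,\nu)}\,\om_{m(\la)}(D^\nu_{\la\mu})$.
\end{prop}
\begin{proof}
Complete the first $n$ rows of the board to a square, with $L(x_iz_j)$ in box $(i,j)$, with $1^n$ on top, and with $\nu[02]$ on the right. This gives an element $D^\nu_{\la\mu}(x;z)\in\cB$.

We claim that $D^\nu_{\la\mu}(1/z;z)=D^\nu_{\la\mu}$. Each box $(i,i)$ then applies $E$, so at most one of its outputs is $1$. All $n$ ones on top of the square come from these boxes, so each of them has exactly one such output. The top edge of $(1,1)$ is $1$, so its right edge is not, and the rest of row $1$ is frozen. The same argument now applies to $(2,2)$, and so on. This proves the claim.

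Define a linear map
\[
\Gamma(x;z):\ \la\mapsto\sum_{\mu,\nu}\ka^{\beta(\la,\mu,\nu)}\om_{m(\la)}\big(D^\nu_{\la\mu}(x;z)\big)\ \nu\otimes\mu .
\]
By Lemma~\ref{lem:crit} we must show that $\Gamma(1/z;z)\,p^*_I=p_I^*\otimes p_I$. Transport preserves $m$, and it commutes with the three substitutions $[01]$, $[02]$, $[13]$ because they preserve order. By the Yang--Baxter equation, $\Gamma$ therefore intertwines transport in $x$ on $\la$ with transport in $x$ on $\nu$. Using also \eqref{eq:RE} and the constant top boundary, $\Gamma$ is covariant in $z$ with respect to $\mu$. Set $k=m(I)$ and $y=1/z_\ci$. By \eqref{eq:points} it is enough to prove that
\[
\Gamma(1/z_\bu,y;\,1/y,z_\bu)\big(\bu^{n-k}G^\bu(y)\big)
=\bu^{n-k}G^\bu(y)\otimes\ci^kG^\ci(z_\bu).
\]

On the left side the first $n-k$ rows are frozen, so only words $\nu=\bu^{n-k}\nu'$ occur. Remove these rows. Attaching the staircase of $\Psi(y)$ to the left of what remains gives the staircase of $\Psi(y,1/y,z_\bu)$. A word of $\Psi(y)$ that contains a $3$ contributes nothing, because this $3$ could not leave the first $k$ rows. So by (A), the coefficient of $\nu\otimes\mu$ on the left side is
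\[
\ka^{3m(\nu)+m(\mu)-k+\pty(m(\mu)+m(\nu))}\,
\om_k\big(\Psi(y,1/y,z_\bu)_{\nu'[02]\mu[13]}\big).
\]
By \eqref{eq:split} and covariance,
\begin{equation}\label{eq:pairs}
\Psi(y,1/y)\ \text{ is the transport of }\ \Psi(y_1,1/y_1)\cdots\Psi(y_k,1/y_k).
\end{equation}
In particular it contains no $1$, so $\Psi(y,1/y,z_\bu)=\Psi(y,1/y)\Psi(z_\bu)$. The coefficient therefore vanishes unless $\mu=\ci^k\mu'$, and then (B) shows that it equals $G^\bu(y)_{\nu'}G^\ci(z_\bu)_{\mu'}$.
\end{proof}

To construct the functionals we recall the link pattern basis for words in $\{2,3\}$. The {\em excess\/} of such a word is the number of $2$s minus the number of $3$s. Its {\em height\/} is the largest excess of a prefix, the empty prefix included. Match $3$s with later $2$s as one matches opening and closing parentheses. The number of unmatched $2$s is then the height. The {\em link pattern\/} of the word is obtained by placing the tensor
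\[
u=32+v^{-1}\,23
\]
in each matched pair of positions. It equals the word plus a combination of words with larger prefix excesses. Hence the link patterns form a basis.

Set $\delta=1$ in the orthogonal case and $\delta=0$ in the symplectic case. The words of height greater than $\delta$ span the same space $N$ as their link patterns. Let $M$ be the span of the other link patterns, and let $\Pi$ be the projection onto $M$ along $N$. It preserves the numbers of $2$s and $3$s, and the definitions give
\begin{equation}\label{eq:Pi}
\Pi(w3)=\Pi(w)3,\qquad
\Pi(ww')=\Pi(w)\Pi(w')\ \text{ if $\delta=0$ and $w$ has excess $0$.}
\end{equation}
On these two colors we have $E=v\,uu^{\mathsf T}$, so $E_i$ acts on link patterns by the Temperley--Lieb rule. Up to a scalar, it connects the strands ending at $i$ and $i+1$ and creates a new matched pair in these positions. The scalar is zero if two equal unmatched letters are connected. In particular, $M$ is stable under each $E_i$.

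A {\em filling\/} of the board is a coloring of its edges, together with a set of {\em marked\/} inner boxes, such that:
\begin{enumerate}
\item[(i)] in a marked inner box, top $=$ left and right $=$ bottom;
\item[(ii)] in an unmarked inner box or a roof box, the two inputs have different colors, and the outputs have the same two colors in either order.
\end{enumerate}
A box as in (ii) with top $=$ left is a {\em turn}, and its {\em slope\/} is $\sgn(\text{top}-\text{right})$. Expanding $L=E+v\eta$ writes $D^\nu_{\la\mu}$ as a sum over fillings. A marked box has weight $v\eta(x_\square)$, a turn has weight $v^{\text{slope}}$, and the other boxes in (ii) have weight $1$. The {\em wall word\/} lists the top and right colors of the first wall box, then those of the second, and so on.

We join the edges colored $2$ or $3$ into {\em chains}. If a roof or inner box has two such edges, join them. If it has four, join top to right and left to bottom when the box is unmarked, and join left to top and bottom to right when it is marked. A chain that starts at a boundary edge of color $2$ is {\em loose\/} if it ends at a wall box.

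\begin{lemma}\label{lem:chain}
Fix the boundary, the marked boxes, the edges of color $0$, and the edges of color $1$; this fixes the chains. Sum the subword of $2$s and $3$s of the wall word over all corresponding fillings, with the weights above. The result is a multiple of a link pattern with one unmatched $2$ for each loose chain. This remains true if $E$ is also applied to the two edges of some wall boxes with colors in $\{2,3\}$, provided that these two edges are joined.
\end{lemma}
\begin{proof}
Sweep the board from its upper right boundary to the wall. The subword starts as $2^{m(\nu)}3^{m(\mu)}$, which is a link pattern without matched pairs. Since $E$ is symmetric, an unmarked box with four colors in $\{2,3\}$ applies some $E_i$ to the subword. Every other box multiplies it by a scalar. Now use the Temperley--Lieb rule.
\end{proof}

\section{Maximal orthogonal Grassmannians}\label{sec:OG}

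Let $X=\OG(n,2n)$. Consider the following equations for a tensor $A$ of degree two:
\begin{equation}\label{eq:A}
EA=0,\qquad(E_1-E_3)E_2(AA)=0.
\end{equation}
Any solution is a constant wall, because $E_1-E_3$ annihilates $R_2(xy)AA$.

If $A$ is a solution that uses only colors greater than $c$, then $cc+A$ is a solution. Indeed, $(E_1-E_3)E_2$ annihilates $cccc$, sends $cc\,A$ to $\sum_{d,d'}(dccd'-cdd'c)A_{dd'}$, and sends $A\,cc$ to the negative of this. In particular, $22+33$ is a solution.

Let $\cB$ be generated by the four coefficients of a tensor $A$ in the colors $\{2,3\}$, subject to \eqref{eq:A}. We use the wall
\[
K(x)=J(x)=00+11+A.
\]
For a word $w$ of length $2k$ in $\{2,3\}$, let $\Phi(w)\in\{0,1\}$ be its coefficient in $(22+33)^k$, and extend $\Phi$ linearly.

\begin{lemma}\label{lem:omO}
There is a linear functional $\om$ on $\cB$ with $\om((A^k)_w)=\Phi(\Pi w)$. For all $\xi\in\cB$ it satisfies
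\[
\om(A_{22}\xi)=\om(A_{23}A_{22}\xi)=0,\quad
\om(A_{23}A_{23}\xi)=v^{-1}\om(\xi),\quad
\om(\xi A_{33})=\om(\xi).
\]
\end{lemma}
\begin{proof}
We must show that $\Phi\Pi$ vanishes on $E_iw$ and $E_{i+1}(E_i-E_{i+2})w$ for odd $i$. For $w\in M$ this holds because $M$ is stable and $22+33$ solves \eqref{eq:A}. Let $w\in N$ be a word. It has a prefix of even length and excess at least $2$. Both expressions lie in $N$, except possibly the second one when $i+1$ is the only such length. In that case positions $i,\dots,i+3$ of $w$ read $2233$, so $E_iw=E_{i+2}w=0$.

The two vanishing statements hold because $22$ and $2322$ have excess $2$, and the last identity follows from \eqref{eq:Pi}. For the remaining one, note that $2323\,w\equiv 2u3\,w$ modulo $N$ and that $\Phi(2u3)=v^{-1}$. If $w\in N$, then $2u3\,w\in N$. If $w$ is a link pattern without unmatched $2$s, then $2u3\,w\in M$. The identity follows in both cases. Finally let $w=w_12w_2$ be a link pattern whose only unmatched $2$ is the one shown. Then
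\[
\Pi(2u3\,w)=2u3\,w_12w_2+v^{-1}\,2u2\,w_13w_2,
\]
since this is a link pattern in $M$ and its second term lies in $N$. The identity follows from $\Phi(2u2)=0$.
\end{proof}

\begin{prop}\label{prop:O}
The hypotheses of Proposition~\ref{prop:red} hold with $\om_k=\om$ for all $k$.
\end{prop}
\begin{proof}
Equation \eqref{eq:two} gives $\Psi(x,1/x)=v\,00+v^{-1}A$, which contains no $1$. Condition (A) follows from Lemma~\ref{lem:twocol} and $\om(A_{22}\xi)=0$.

Set $r=m(\nu)$. The word $\nu[02]3^k$ has $k-r$ zeros and $k+r$ other letters, so \eqref{eq:pairs} gives $\Psi(y,1/y)_{\nu[02]3^k}=\ka^{-2r}Z(y)_{\nu[02]3^k}$. Define $f_k(y)_\nu=\ka^r\om(Z(y)_{\nu[02]3^k})$. By Lemma~\ref{lem:omO}, each part of Lemma~\ref{lem:Z} implies the corresponding hypothesis of Lemma~\ref{lem:char}. Here part (a) is applied twice, and we use $K_{20}=K_{03}=0$. The degree bound holds because $y_1$ occurs only in the first row of the staircase. Hence $f_k=G^\bu$.

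The factor $\Psi(\tilde y)_{\mu[13]}$ in (B) is a polynomial in $A_{33}$, in which we may replace $A_{33}$ by $1$. By Lemma~\ref{lem:twocol} it then equals $\ka^{-m(\mu)}G^\ci(\tilde y)_\mu$. Since $k$, $r$, and $m(\mu)$ are even, this proves (B).
\end{proof}

An {\em orthogonal puzzle\/} is a filling $\pi$ of the board in which the two edges of each wall box have the same color and at most one chain is loose. Let $d(\pi)$ be the number of marked boxes plus the sum of the slopes of all turns. If $\pi$ has boundary $(\la,\mu,\nu)$, set
\begin{equation}\label{eq:e}
e(\pi)=\tfrac12\big(|\nu|-|\la|-|\mu|+d(\pi)\big)+\tfrac14\beta(\la,\mu,\nu).
\end{equation}

\begin{thm}\label{thm:OG}
The structure constants \eqref{eq:c} of $\OG(n,2n)$ are given by
\[
c^\nu_{\la\mu}=(-1)^{|\nu|-|\la|-|\mu|}\sum_\pi q^{e(\pi)}\prod_{\square\ \mathrm{marked}}\eta(x_\square),
\]
where the sum is over all orthogonal puzzles with boundary $(\la,\mu,\nu)$.
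\end{thm}
\begin{proof}
By Propositions~\ref{prop:red} and~\ref{prop:O} we must evaluate $\om(D^\nu_{\la\mu})$. Group the fillings as in Lemma~\ref{lem:chain}. The projection $\Pi$ annihilates each group with two or more loose chains and fixes the others. In the remaining groups we may thus replace the wall by $00+11+22+33$, which selects the puzzles. The roof and inner boxes of a puzzle have total weight $v^{d(\pi)}\prod\eta(x_\square)$.
\end{proof}

Setting $z_n=1$ gives the rule for $\OG(n-1,2n-1)$ with the torus of $\mathrm{SO}(2n-1)$.

\begin{example}
Let $X=\OG(3,6)\cong\mathbb P^3$ and $\la=\mu=\ci\bu\ci=(1)$. Set all $z_i=1$, so that only puzzles without marks contribute. For $\nu=\bu\ci\ci=(2)$, two fillings satisfy the condition on wall boxes. One of them has two loose chains and the other has $e=0$, so $c^\nu_{\la\mu}=1$. For $\nu=\bu\bu\bu=(2,1)$ there is one puzzle, with wall word $00\,11\,33$, and $c^\nu_{\la\mu}=-q$.
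\end{example}

\section{Lagrangian Grassmannians}\label{sec:LG}

Let $X=\LG(n,2n)$ and set $\zeta(x)=(1-q)x/(1-qx^2)$. Suppose that $a,b\in V\otimes\cB$ satisfy
\begin{equation}\label{eq:W}
E(aa)=(v+v^{-1})aa,\qquad E(bb)=(v+v^{-1})bb,\qquad E(ab)=E(ba).
\end{equation}
Write $P=ab+ba$, $Q=aa+bb$, and $Y=E(ab)$, and define
\begin{align*}
K(x)&=P+v\eta(x^2)Y+\zeta(x)Q,\\
J(x)&=Y+\zeta(x)Q+v\eta(x^2)P=v\eta(x^2)\,K\big(1/(vx)\big).
\end{align*}
For $t=\pm1$ set $\gamma_t=a+tb$, so that $K(t)=t\gamma_t\gamma_t$.

\begin{lemma}\label{lem:wall}
Transport from $(t,y,1/y)$ to $(y,1/y,t)$ takes $\gamma_tK(y)$ to $K(y)\gamma_t$. Furthermore, $K$ is a wall.
\end{lemma}
\begin{proof}
The first claim says that
\begin{equation}\label{eq:three}
R_1(ty)\,\gamma_tK(y)=R_2(ty)\,K(y)\gamma_t .
\end{equation}
Replacing $(b,y)$ by $(-b,-y)$, we may assume that $t=1$. By \eqref{eq:W}, the operator $E_1E_2E_1-E_1=E_2E_1E_2-E_2$ takes the same value on $aab$, $aba$, and $baa$. Dividing this value by $v+v^{-1}$ gives
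\[
\Omega:=E_1(aY)-aab=E_2(Ya)-baa.
\]
Multiply \eqref{eq:three} by $(1-qy)(1-qy^2)$. On either side, the terms with two $a$'s and one $b$ add up to
\[
(1-qy)\big[(1-q)y(aab+baa)+(1-qy^2)aba-v(1-y^2)(aY+Ya)\big]+q(1-y)(1-y^2)\Omega .
\]
The terms with one $a$ and two $b$'s agree by symmetry. On $aaa$ and $bbb$ the operators $R_1$ and $R_2$ act by the same scalar. This proves \eqref{eq:three}.

Next write
\[
K(x)=\Big(P-\frac{2Y}{v+v^{-1}}\Big)+\frac{1-q}{1-qx^2}\Big(\frac{1+x^2}{v+v^{-1}}\,Y+xQ\Big).
\]
The matrix $E$ acts on the two summands by $0$ and $v+v^{-1}$. It follows that $R(x^{-2})K(x)=K(1/x)$.

Multiply the difference of the two sides of \eqref{eq:RE} by
\[
(x-qy)(1-qxy)(1-qx^2)(1-qy^2).
\]
The result is a polynomial of degree at most $4$ in each of $x$ and $y$. It vanishes for $x=y$, for $xy=1$ by the last paragraph, and for $x=\pm1$ and $y=\pm1$ by the first claim. It is therefore a constant tensor times $(x-y)(1-xy)(1-x^2)(1-y^2)$. Set $H=R(0)=R(\infty)^{-1}$ and $A=K(0)$. Letting first $x$ and then $y$ tend to $0$, we see that the constant vanishes if $H_1^{-1}H_2AA=H_3^{-1}H_2AA$. Equivalently, we need $\Theta=H_2^{-1}H_1H_3^{-1}H_2$ to fix $AA$.

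Two applications of \eqref{eq:three} at $y=0$ give $\Theta(\gamma_t\gamma_tA)=A\gamma_t\gamma_t$, and the braid relations for $H$ give $\Theta E_1=E_3\Theta$. Since $A=\frac12(1-\frac v2E)(\gamma_1\gamma_1-\gamma_{-1}\gamma_{-1})$, we obtain $\Theta(AA)=AA$.
\end{proof}

We now construct a solution of \eqref{eq:W}. A {\em state\/} is a vector $\ep=(\ep_0,\ep_1,\ep_2,\ep_3)\in\{\pm1\}^4$. Call $a_d$ and $b_d$ the {\em letters\/} of color $d$ and signs $+1$ and $-1$. Letters act from the right on the span of the states by the following rule.
\begin{equation}\label{eq:fock}
\parbox{0.8\textwidth}{The letter of color $d$ and sign $\sigma$ gives zero unless $\sigma=\ep_d$. In that case it multiplies by $\ka^{\sigma(\ep_0+\dots+\ep_{d-1})}$ and replaces $\ep_d$ by $-\ep_d$.}
\end{equation}
Then $a_d^2=b_d^2=0$ and $P_{dd}=1$. Letters $\xi_c,\xi_d$ of colors $c<d$ and signs $\sigma,\sigma'$ satisfy $\xi_d\xi_c=v^{\sigma\sigma'}\xi_c\xi_d$. These relations imply \eqref{eq:W}. For $c\ne d$ and $s=\sgn(c-d)$ they also give
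\begin{equation}\label{eq:entries}
\begin{gathered}
Y_{cd}=v^sP_{cd},\qquad P_{cd}=v^{-s}P_{dc},\qquad Q_{cd}=v^sQ_{dc},\\
J(x)_{cd}=\zeta(x)\big((vx)^sP_{cd}+Q_{cd}\big),\qquad
K(x)_{cd}=\zeta(x)\big(x^{-s}P_{cd}+Q_{cd}\big).
\end{gathered}
\end{equation}
The {\em value\/} of a product of letters at $\ep$ is the scalar by which it multiplies $\ep$ on the way to its final state.

For the colors $2$ and $3$ we need a larger algebra. Let $\cA$ be generated by $\bar a_2,\bar a_3,\bar b_2,\bar b_3$, subject only to \eqref{eq:W}. Let $\cB$ be the tensor product of $\cA$ with the algebra of $4\times4$ matrices indexed by $(\ep_0,\ep_1)$. The letters of colors $0$ and $1$ are the matrices \eqref{eq:fock}, and for $d=2,3$ we set
\[
a_d=\ka^{\ep_0+\ep_1}\otimes\bar a_d,\qquad b_d=\ka^{-\ep_0-\ep_1}\otimes\bar b_d .
\]
Then \eqref{eq:W} holds in $\cB$. So do the other relations above whenever they involve a color in $\{0,1\}$.

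\begin{lemma}\label{lem:omL}
Let $\ep$ be a state with $\ep_2=-\ep_3$. There is a linear functional $\om_\ep$ on $\cB$ given on a product of letters as follows: apply $\Pi$ to the subword of colors $2$ and $3$, leaving all signs in place, and take the value at $\ep$. It has these properties.
\begin{enumerate}
\item[(a)] It vanishes on a product whose first color in $\{2,3\}$ is $2$.
\item[(b)] $\om_\ep(Y_{23}\xi)=\ka^{-1}\om_{\ep'}(\xi)$, where $\ep'=(\ep_0,\ep_1,-\ep_2,-\ep_3)$.
\item[(c)] A first letter of color $0$ or $1$, or a last letter of color $0$, $1$, or $3$, can be removed according to \eqref{eq:fock}. Here the state after a product is obtained by reversing $\ep_d$ once for each letter of color $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
It is enough to check that the rule respects the relations of $\cA$. Let $\Phi(w;\sigma)$ be the value of the product with color word $w$ in $\{2,3\}$ and sign sequence $\sigma$, and set $F(w;\sigma)=\Phi(\Pi w;\sigma)$. We need
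\[
F(E_iw;\sigma)=
\begin{cases}(v+v^{-1})F(w;\sigma)&\text{if $\sigma_i=\sigma_{i+1}$,}\\
F(E_iw;s_i\sigma)&\text{otherwise.}\end{cases}
\]
For $w\in M$ this holds because $M$ is stable and \eqref{eq:fock} satisfies \eqref{eq:W}. Let $w\in N$ be a word. If a prefix of length other than $i$ has positive excess, then $E_iw\in N$ and both sides vanish. Otherwise $w=w_1\,23\,w_2$, where $w_1$ has length $i-1$ and excess $0$. By \eqref{eq:Pi} we have $\Pi E_iw=\Pi(w_1)\,u\,\Pi(w_2)$. This lies in the image of $E_i$, which settles the second case. After a word of excess $0$ we still have $\ep_2=-\ep_3$, so $u$ with two equal signs acts by zero. This settles the first case.

Part (a) is clear, and (c) follows from \eqref{eq:Pi}. The element $Y_{23}$ is the color tensor $u$ with signs $(+,-)$. It has value $\ka^{-1}$ when $\ep_2=-\ep_3$, and $\Pi(uw)=u\Pi(w)$. This proves (b).
\end{proof}

The tensors $K$ and $J$ are symmetric in $a$ and $b$, and exchanging $a$ with $b$ in \eqref{eq:fock} corresponds to $\ep\mapsto-\ep$. Hence $\om_\ep$ and $\om_{-\ep}$ agree on products of entries of $K$ and $J$.

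\begin{lemma}\label{lem:pair}
Set $\tau_c=\sgn(1-c)$. On states with $\ep_1=t$, the tensor $\Psi(x,1/x)$ is obtained from $K(x)$ by deleting all words that contain $1$, and multiplying each letter of color $c$ and sign $t$ by $v^{\tau_c}$.
\end{lemma}
\begin{proof}
By symmetry we may take $t=1$. Write $\zeta=\zeta(x)$, $\zeta'=\zeta(1/x)$, and $\theta=v(x-x^{-1})/(1-q)$. Then
\[
v\eta(x^2)=\zeta\theta,\qquad v\eta(x^{-2})=-\zeta'\theta,\qquad
x^{\pm1}+v^{\pm1}\theta=\frac1{\zeta'},\qquad 1-\theta^2=\frac1{\zeta\zeta'} .
\]
Let $c\ne1$ and $\tau=\tau_c$, and abbreviate $\Psi=\Psi(x,1/x)$. By \eqref{eq:two} and \eqref{eq:entries},
\[
\Psi_{c1}=\zeta\zeta'\theta\big(-(vx)^\tau P_{1c}-Q_{1c}+x^\tau P_{c1}+v^\tau Q_{c1}\big)=0 .
\]
Now let $d\ne1$. Move the letters of color $1$ to the left in \eqref{eq:two}. Since $\ep_1=1$, only $a_1b_1$ survives, and it acts as $1$. We obtain
\[
\Psi_{cd}=\zeta\zeta'\,(x^\tau b_c+v^\tau a_c)\big((v/x)^{\tau_d}a_d+b_d\big)+v^\tau\zeta\theta\,J(1/x)_{cd}.
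\]
If $\tau_d=\tau$, substitute $J(1/x)=Y+\zeta'Q-\zeta'\theta P$. This gives
\[
\Psi_{cd}=v^\tau P_{cd}+v^\tau\zeta\theta\,Y_{cd}+\zeta\,(v^{2\tau}a_ca_d+b_cb_d).
\]
If $\tau_d=-\tau$, substitute $J(1/x)_{cd}=\zeta'((x/v)^\tau P_{cd}+Q_{cd})$. This gives
\[
\Psi_{cd}=\zeta x^\tau(v^\tau a_cb_d+v^{-\tau}b_ca_d)+\zeta Q_{cd}.
\]
In both cases the result is the stated rescaling of $K(x)_{cd}$.
\end{proof}

Define the state
\[
\ep(k)=\big((-1)^k,\,-(-1)^k,\,-1,\,+1\big).
\]

\begin{prop}\label{prop:L}
The hypotheses of Proposition~\ref{prop:red} hold with $\om_k=\om_{\ep(k)}$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:pair}, $\Psi(x,1/x)$ contains no $1$. Consider entries of $J$ in the colors $\{0,1\}$, acting on states with $\ep_0=-\ep_1$. They preserve this condition, $Q$ acts by zero, and $P_{cd}$ has value $\ka^{-\sgn(c-d)}$. So their values are the scalars of Lemma~\ref{lem:twocol}. The product $\Psi(y)_{\la[01]}$ has $k-m(\la)$ letters of color $0$, so it changes $\ep(k)$ to $\ep(m(\la))$. Together with Lemma~\ref{lem:omL}(a), this proves (A).

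For products without the color $1$, let $\om_k'$ be defined like $\om_k$, but with $\ep_1$ omitted from the exponents in \eqref{eq:fock}. Set $r=m(\nu)$ and $f_k(y)_\nu=\ka^r\om_k'(Z(y)_{\nu[02]3^k})$. We show that $f_k=G^\bu$ by checking the hypotheses of Lemma~\ref{lem:char}.

In Lemma~\ref{lem:Z}(a), the functional annihilates the terms that begin with $K_{20}$, $K_{22}$, $P_{23}$, or $Q_{23}$. What remains of $K(y_1)_{23}$ is $v\eta(y_1^2)Y_{23}$. The factor $Y_{23}$ contributes $\ka^{-1}$ and changes $\ep(k)$ to $-\ep(k-1)$. This gives hypothesis (a). Hypothesis (b) follows from Lemma~\ref{lem:Z}(b), since $K(0)_{03}=0$ and $y_1$ occurs only in the first row. The first half of (c) follows from Lemma~\ref{lem:Z}(c), since $K_{00}=P_{00}$ and $K_{33}=P_{33}$ have value $1$.

For the second half of (c), write $K(t)=t\gamma_t\gamma_t$ and transport the second $\gamma_t$ to the last position. Lemma~\ref{lem:wall} gives
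\[
Z(t,y')_{0^k3^k}=t\,(a_0+tb_0)\,Z(y')_{0^{k-1}3^{k-1}}\,(a_3+tb_3).
\]
The factor $a_0+tb_0$ contributes $t^k$ and changes $\om'_k$ to $\om'_{k-1}$. The last factor acts when $\ep_0=1$, $\ep_2=-1$, and $\ep_3=(-1)^{k-1}$, so it contributes $t^{k-1}$. The total is $t^{2k}=1$. Hence $f_k=G^\bu$.

We now compare $\om_k$ on $\Psi(y,1/y)$ with $\om_k'$ on $Z(y)$, using \eqref{eq:pairs} and Lemma~\ref{lem:pair}. A letter of color $c$ and sign $\sigma$ is rescaled by $\ka^{\tau_c(1+\sigma\ep_1)}$. For $c\ge2$ we must also restore the omitted factor $\ka^{\sigma\ep_1}$, so each of these $k+r$ letters gains $\ka^{-1}$. The $k-r$ letters of color $0$ have alternating signs starting with $-\ep_1$, so together they gain $\ka^{k-r-\pty(k+r)}$. Therefore
\[
\om_k\big(\Psi(y,1/y)_{\nu[02]3^k}\big)=\ka^{-3r-\pty(k+r)}G^\bu(y)_\nu .
\]

The state after this factor is $((-1)^r,-(-1)^k,-(-1)^r,(-1)^k)$. By Lemma~\ref{lem:omL}(c) it remains to find the value of $\Psi(\tilde y)_{\mu[13]}$ at this state. Here $\ep_1=-\ep_3$ and $\ep_0+\ep_2=0$. As in the proof of (A), we obtain the scalars of Lemma~\ref{lem:twocol}, except that each letter of color $1$ and sign $\sigma$ has an extra factor $\ka^{\sigma\ep_0}$. These letters have alternating signs, and their number has the parity of $l=m(\mu)$. The value is thus
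\[
\ka^{-l-(-1)^{k+r}\pty(l)}\,G^\ci(\tilde y)_\mu .
\]
Since $\pty(k+r)+(-1)^{k+r}\pty(l)=\pty(k+r+l)$, this proves (B).
\end{proof}

Consider a filling of the board with boundary $(\la,\mu,\nu)$. Starting from the state $\ep(m(\la))$, read its wall word. An edge of color $d$ receives the {\em sign\/} $\ep_d$ and the {\em charge\/} $\ep_d(\ep_0+\dots+\ep_{d-1})$, after which $\ep_d$ is reversed. A {\em Lagrangian puzzle\/} is a filling $\pi$, together with a set of marked wall boxes, such that:
\begin{enumerate}
\item[(iii)] the two edges of a marked wall box have opposite signs;
\item[(iv)] the two edges of an unmarked wall box have different colors;
\item[(v)] no chain is loose, where we now also join the two edges of every unmarked wall box with colors $\{2,3\}$.
\end{enumerate}
An unmarked wall box counts as a turn, with slope $\sgn(\text{top}-\text{right})$, if its signs are opposite. It is called {\em special\/} if they are equal. Define $d(\pi)$ as before, now including the marked wall boxes and the turns on the wall. Let $e(\pi)$ be the right side of \eqref{eq:e} plus one quarter of the sum of all charges.

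\begin{thm}\label{thm:LG}
The structure constants \eqref{eq:c} of $\LG(n,2n)$ are given by
\[
c^\nu_{\la\mu}=(-1)^{|\nu|-|\la|-|\mu|}\sum_\pi q^{e(\pi)}
\prod_{\square\ \mathrm{marked}}\eta(x_\square)\prod_{(n+j,j)\ \mathrm{special}}\zeta(z_j),
\]
where the sum is over all Lagrangian puzzles with boundary $(\la,\mu,\nu)$.
\end{thm}
\begin{proof}
By Propositions~\ref{prop:red} and~\ref{prop:L} we must evaluate $\om_{m(\la)}(D^\nu_{\la\mu})$. Split $J(z_j)$ into the marked part $v\eta(z_j^2)P$ and the unmarked part $Y+\zeta(z_j)Q$. The unmarked part is fixed by $E/(v+v^{-1})$, so the last statement of Lemma~\ref{lem:chain} applies to the unmarked wall boxes. Hence $\Pi$ annihilates the groups of fillings that violate (v) and fixes the others. We may therefore impose (v) and evaluate by \eqref{eq:fock}.

For a given wall word only the signs assigned above contribute, and the letters then give $\ka$ raised to the sum of the charges. A marked wall box vanishes unless (iii) holds, and an unmarked one vanishes unless (iv) holds. By \eqref{eq:entries}, the remaining factor of an unmarked wall box is $v^{\text{slope}}$ for a turn and $\zeta(z_j)$ for a special box.
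\end{proof}

\begin{cor}
Let $X$ be $\OG(n,2n)$ or $\LG(n,2n)$.
\begin{enumerate}
\item[(a)] For every puzzle, $e(\pi)$ is a non-negative integer and the number of special boxes is even.
\item[(b)] In the non-equivariant limit, $(-1)^{|\nu|-|\la|-|\mu|}c^\nu_{\la\mu}=\sum_\pi q^{e(\pi)}$, where the sum is over the puzzles without marked boxes.
\item[(c)] The coefficient of $\cO^\nu$ in $\cO^\la\cdot\cO^\mu\in K_T(X)$ is
\[
(-1)^{|\nu|-|\la|-|\mu|}\sum_{e(\pi)=0}\ \prod_{\square\ \mathrm{marked}}(x_\square-1)\prod_{(n+j,j)\ \mathrm{special}}z_j .
\]
\end{enumerate}
\end{cor}
\begin{proof}
By \eqref{eq:act}, $c^\nu_{\la\mu}$ is a rational function of $q$ and $z$ that is invariant under $z\mapsto-z$, and it is regular at $q=0$. For real $z_1>\dots>z_n>1$, each product of factors $\eta$ and $\zeta$ is a power series in $q$ with positive constant term. So the lowest order terms cannot cancel in the sum over any non-empty set of puzzles. Grouping the puzzles by $e(\pi)$ modulo $\mathbb Z$ and by the parity of the number of special boxes gives (a). Part (b) follows from $\eta(1)=0$ and $\zeta(1)=1$, and (c) follows by setting $q=0$.
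\end{proof}

The factors $z_j$ in (c) can be paired into factors $z_iz_j=1+(z_iz_j-1)$. The sum is then a polynomial in the elements $e^{-\alpha}-1$ with non-negative coefficients, in accordance with \cite{AGM}.

\begin{example}
Let $X=\LG(2,4)$, $\la=\mu=\ci\bu=(1)$, and $\nu=\bu\ci=(2)$. There are twelve puzzles, with wall words $12\,31$, $13\,21$, and $23\,11$. They give
\[
c^\nu_{\la\mu}=\big(1+q\eta(z_1/z_2)\big)
\Big(\big(1+q\eta(z_1^2)\big)\big(1+\eta(z_2^2)\big)+\zeta(z_1)\zeta(z_2)+q\eta(z_2^2)\Big).
\]
At $z_1=z_2=1$ this is the classical coefficient $2$.
\end{example}

\begin{example}
Let $X=\LG(3,6)$, $\la=\ci\ci\bu=(1)$, $\mu=\ci\bu\ci=(2)$, and $\nu=\bu\ci\bu=(3,1)$. There are six puzzles without marks:
\[
\begin{array}{c|cccccc}
\text{wall word}&12\,30\,13&13\,20\,13&10\,23\,13&12\,31\,03&13\,21\,03&23\,10\,13\\ \hline
e(\pi)&0&0&1&1&1&1
\end{array}
\]
So $c^\nu_{\la\mu}=-(2+4q)$ in the non-equivariant limit. The constant term $-2$ is the value given by the Pieri rule of \cite{BR}.
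\end{example}

\end{document}
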